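# Convergence of the P(φ)₂ quantum field theory to the Lieb–Liniger Bose gas in the nonrelativistic limit regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive many-body quantum mechanics from the P(φ)₂ quantum field theory, in infinite volume and without cutoffs, as the speed of light $1/\varepsilon$ tends to infinity. For every particle number, the dynamics converges in norm to that of the Bose gas with delta interaction. The error is $O(\varepsilon^\theta(1+|t|))$ for any $\theta<1/2$, and the interaction may be repulsive or attractive. The proof rests on a multiscale decomposition of the field operator by frequency, in which the small component enters only through nested commutators. As a consequence, all Wightman functions converge to those of the quantum nonlinear Schrödinger field. By combining two error bounds valid on different time scales, we also show that the scattering matrix converges to the factorized Bethe scattering matrix. This extends Dimock's two-particle theorem of 1977 to any number of particles.

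## 1. Introduction

Nonrelativistic quantum mechanics is believed to describe the slow particles of a relativistic quantum field theory. This can be proved only where interacting fields are known to exist. The basic example is the P(φ)₂ model in two space-time dimensions, constructed at weak coupling by Glimm, Jaffe and Spencer [11, 12]. In dimensionless variables its field solves the quantum nonlinear Klein–Gordon equation

$$
\varepsilon^2\partial_{tt}\varphi-\partial_{yy}\varphi+\varepsilon^{-2}\varphi+\varepsilon^{-3/2}:\!P'(\varepsilon^{1/2}\varphi)\!:\;=0,\qquad (t,y)\in\mathbb R^2. \tag{1.1}
$$

Here $\varepsilon$ is the inverse of the speed of light and the colons denote Wick ordering. The polynomial $P$ is real and even, has a positive leading coefficient, and satisfies $P(0)=P''(0)=0$. For quartic $P$ the coupling in (1.1) is independent of $\varepsilon$. The substitution $\varphi(t,y)=\varepsilon^{-1/2}\phi(t/\varepsilon^2,y/\varepsilon)$ gives the model with unit bare mass and coupling $\varepsilon$,

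$$
(\partial_{tt}-\partial_{xx}+1)\phi+\varepsilon:\!P'(\phi)\!:\;=0. \tag{1.2}
$$

Let $m$ be its physical mass. Formally, as $\varepsilon\to0$,

$$
\varphi\approx \tfrac1{\sqrt2}\big(e^{-imt/\varepsilon^2}\psi+e^{imt/\varepsilon^2}\psi^*\big), \tag{1.3}
$$

where $\psi$ is the nonrelativistic Bose field whose $N$-particle Hamiltonian is the Lieb–Liniger operator [15]

$$
h_N=-\frac12\sum_{i=1}^N\partial_{y_i}^2+g\sum_{i<l}\delta(y_i-y_l),\qquad g=\frac{P^{(4)}(0)}8. \tag{1.4}
$$

This operator acts on $L^2_{\rm sym}(\mathbb R^N)$ and is defined by its quadratic form on $H^1$.

For classical fields, limits of the type (1.3) are well understood; see [3, 16] and, for recent rates, [2]. For free quantum fields on curved backgrounds, see [19]. For the interacting model, Dimock [7] proved that the two-particle scattering amplitude and binding energy converge to those of $h_2$. His proof uses the Bethe–Salpeter analysis developed in [8, 21]. The three-particle region has been studied at small fixed coupling in [5, 18]. The perturbation series for the scattering matrix is asymptotic at fixed momenta [9], but it is not uniform at the momenta $O(\varepsilon)$ relevant here. For integrable models, the Lieb–Liniger limit has been obtained by form factor calculations [14].

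To our knowledge, neither the limit of the dynamics for general $N$ nor that of the full set of Wightman functions has been proved. The main difficulty is that (1.2) must be followed for times $\varepsilon^{-2}$ without conservation of particle number. For $N\ge4$, the states of $N$ slow particles lie in the continuum of states with fewer, fast particles, and these dominate the Euclidean correlations at long times.

The purpose of this paper is to prove the limit for every $N$. We decompose by frequency, in the spirit of the multiscale method of Bao, Cai, Jia and Tang [1] for the Dirac equation. That method projects the solution onto the two branches of the spectrum, removes the rest frequency, and feeds the small component back into the equation for the large one. It then obtains a uniform result from two bounds that hold in complementary regimes.

Here an energy–momentum cutoff is applied to the field operator, and it produces the creation operators of Haag and Ruelle [13, 20]. The small component annihilates the vacuum exactly, so it acts only where particles meet. Its contribution can be compared with that of a free field and then summed in a Schrödinger resolvent. We also use the multiple reflection method [10] and an inequality of Buchholz [4].

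Section 2 describes the model and the decomposition. Section 3 proves the error bound for the dynamics. Section 4 treats the Wightman functions and the scattering matrix, and Section 5 concludes.

We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $\varepsilon$, of time and of the displayed test functions. The constant may depend on $P$, $N$, exponents, degrees and energy cutoffs. The symbol $\|\cdot\|_{\mathcal S}$ denotes a Schwartz seminorm and $r$ a finite exponent. Both are independent of $\varepsilon$ and may change from line to line. We put $\langle x\rangle=(1+|x|^2)^{1/2}$ and always assume that $\varepsilon$ is sufficiently small.

## 2. The multiscale method

### 2.1. The model

Let $\mu_0$ be the Gaussian measure on $\mathcal S'(\mathbb R^2)$ with covariance $(1-\Delta)^{-1}$ and field $\Phi$. Let $\mu_\varepsilon$ be the infinite volume limit of the normalized measures $\exp(-\varepsilon\int:\!P(\Phi)\!:)\,d\mu_0$. A *polynomial* is a finite sum of random variables

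$$
\int f(z_1,\dots,z_n):\!\Phi^{k_1}\!:(z_1)\cdots:\!\Phi^{k_n}\!:(z_n)\,dz,\qquad f\in\mathcal S,\quad k_i\le\deg P .
$$

We use the following known facts, valid for $0\le\varepsilon\le\varepsilon_0$.

**(A) Reconstruction and spectrum** ([11]; [10, Chapters 6 and 19]). The measure $\mu_\varepsilon$ is Euclidean invariant and reflection positive. Polynomials $Y$ supported at positive times define a dense set of vectors $\mathcal O_\varepsilon Y$ in a Hilbert space $\mathcal H$, with

$$
\langle\mathcal O_\varepsilon Y,\mathcal O_\varepsilon Y'\rangle=\int\overline{\Theta Y}\,Y'\,d\mu_\varepsilon,
$$

where $\Theta$ is time reflection. Euclidean time translation induces $e^{-\sigma H}$. The reconstructed field $\phi$ satisfies the Wightman axioms, with unique vacuum $\Omega$ and momentum operator $\mathsf p$. The time-zero field $\phi(0,\xi)$, $\xi\in\mathcal S(\mathbb R)$, is form bounded by $H+1$ and corresponds to $\Phi$ by the Feynman–Kac formula. The mass spectrum in $[0,3/2]$ is $\{0,m\}$, and $m\to1$ as $\varepsilon\to0$.

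**(B) Moments and field equation** ([6, 12]; [10, Chapters 12 and 18]). Suppose that each $f_i$ is supported in a unit lattice square, and that $n_i$ of the functions are supported in the same square as $f_i$. Then

$$
\Big|\int\prod_i:\!\Phi^{k_i}\!:(f_i)\,d\mu_\varepsilon\Big|\le\prod_i\big(Cn_i^r\|f_i\|_{L^2}\big),
$$

with $C,r$ independent of $\varepsilon$ and of the number of factors. Moreover, $\Phi((1-\Delta)f)+\varepsilon:\!P'(\Phi)\!:(f)$ is orthogonal to all polynomials supported away from $\operatorname{supp}f$.

**(C) Smoothness in the coupling** ([6]). For a polynomial $Y$, the function $\varepsilon\mapsto\int Y\,d\mu_\varepsilon$ is $C^2$ on $[0,\varepsilon_0]$. It is bounded, together with its first two derivatives, by $C\|Y\|_{\mathcal S}$. Its first derivative is minus the sum, over unit squares $Q$, of the covariances of $Y$ and $\int_Q:\!P(\Phi)\!:$.

Let $\mathcal H_\Lambda$ be the spectral subspace $H\le\Lambda$, with projection $\mathbf 1_\Lambda$. A subscript $0$ refers to the free theory. We set

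$$
\omega(p)=\sqrt{m^2+p^2},\qquad \omega_0(p)=\sqrt{1+p^2}.
$$

### 2.2. Multiscale decomposition

Define $j=-\varepsilon^{-1}(\partial_{tt}-\partial_{xx}+1)\phi$ for $\varepsilon>0$, and $j_0=\;:\!P'(\phi_0)\!:$. For a field $A$, write

$$
A(t,x)=\frac1{2\pi}\int e^{iEt-ipx}\tilde A(E,p)\,dE\,dp .
$$

Then $\tilde A(E,p)$ adds $(E,p)$ to the energy and momentum of a state, and $(E^2-\omega_0^2)\tilde\phi=\varepsilon\tilde j$.

Fix a smooth real function $\chi(E,p)$ supported in $\{|E-1|\le0.1,\ |p|\le0.6\}$ and equal to $1$ on $\{|E-1|\le0.09,\ |p|\le0.5\}$. The large and small components of positive frequency are

$$
\hat B(p)=\frac1{\sqrt\pi}\int\chi\,\tilde\phi\,dE,\qquad
\hat J(p)=\frac1{\sqrt\pi}\int\frac{\chi}{E+\omega(p)}\Big(\tilde j-\frac{m^2-1}\varepsilon\tilde\phi\Big)dE. \tag{2.1}
$$

Put $B(x)=(2\pi)^{-1/2}\int e^{-ipx}\hat B(p)\,dp$, and define $J(x)$ likewise. These are fields smeared with Schwartz functions, and they raise the energy by an amount in $[0.9,1.1]$. In particular $B(x)^*\Omega=0$.

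By (A), $\hat B(p)\Omega$ lies on the mass shell. Since $E-\omega=(E^2-\omega^2)/(E+\omega)$, we obtain

$$
[H,\hat B(p)]=\omega(p)\hat B(p)+\varepsilon\hat J(p),\qquad \hat J(p)\Omega=0. \tag{2.2}
$$

The Källén–Lehmann representation gives, with $Z$ the weight of the mass shell,

$$
\langle\hat B(p)\Omega,\hat B(q)\Omega\rangle=\Gamma(p)\delta(p-q),\qquad \Gamma(p)=Z\,\frac{\chi(\omega(p),p)^2}{\omega(p)}. \tag{2.3}
$$

For functions $F$ and $u$ on $\mathbb R^N$, define

$$
\Psi(F)=\frac1{\sqrt{N!}}\int F(x)B(x_1)\cdots B(x_N)\Omega\,dx,\qquad
\mathcal I_\varepsilon u=\Psi(u_\varepsilon),\qquad u_\varepsilon(x)=\varepsilon^{N/2}u(\varepsilon x).
$$

Lemma 3.5 will show that $\Psi$ is bounded on $L^2$. Its range lies in $\mathcal H_{1.1N}$, and $\Psi(F)$ depends only on $\hat F(p)$ for $|p_i|\le0.6$.

We repeatedly use the algebraic identity

$$
XB_1\cdots B_n=\sum_{S\subset\{1,\dots,n\}}\Big(\prod_{i\notin S}B_i\Big)[X,B_S]. \tag{2.4}
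$$

Here $[X,B_S]$ is the nested commutator of $X$ with the $B_i$, $i\in S$, in increasing order, and $[X,B_\emptyset]=X$.

Apply (2.2) to each factor in $\Psi(F)$ and move $J$ to the vacuum by (2.4). For symmetric $F$ this gives the exact equation

$$
(H-Nm)\Psi(F)=\Psi\Big(\sum_ie(p_i)F\Big)+\frac\varepsilon{\sqrt{N!}}\sum_{k=2}^N\binom Nk\int F(x)B(x_{k+1})\cdots B(x_N)D_k\Omega\,dx, \tag{2.5}
$$

where

$$
D_k=[\cdots[J(x_1),B(x_2)],\dots,B(x_k)],\qquad e(p)=\frac{p^2}{m+\omega(\min\{|p|,1\})}.
$$

The Fourier multiplier $e(p)$ equals $\omega(p)-m$ on the support of $\chi$.

### 2.3. The effective Hamiltonian

Fix a smooth real function $\zeta(p)$, equal to $1$ near $0$ and supported in $|p|\le1/100$. Put

$$
\hat J^\flat=\frac1{\sqrt\pi}\int\frac{\chi\,\tilde j}{E+\omega_0}\,dE .
$$

Let $D_k^\flat$ be the commutator $D_k$ formed with $\zeta\hat J^\flat$ and $\zeta\hat B$. We compute its action on the vacuum in the free theory for $k=2,3$.

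In that theory $\hat B_0(q)=\omega_0(q)^{-1/2}a^*(q)$ for $|q|\le0.4$. For a Wick polynomial $A=\;:\!U(\phi_0)\!:$ and $A'=\;:\!U'(\phi_0)\!:$, it follows that

$$
[\tilde A(E,p),\hat B_0(q)]=\frac{\tilde A'(E+\omega_0(q),p+q)}{\sqrt{4\pi}\,\omega_0(q)}.
$$

Thus we need the part of $:\!P^{(k)}(\phi_0)\!:\Omega_0$ with energy in $[k-0.1,k+0.11]$ and momentum at most $0.03$ in absolute value. Because $P$ is even, only $k$-particle states contribute. Their momenta satisfy $|p_i|\le0.4$, by convexity and the inequality

$$
\omega_0(0.4)+(k-1)\,\omega_0\Big(\frac{0.37}{k-1}\Big)>k+0.11 .
$$

In momentum variables we therefore have

$$
\hat D^\flat_{k,0}(q)\Omega_0=\int v_k(p,q)\,\delta\Big(\sum p_i-\sum q_i\Big)\hat B_0(p_1)\cdots\hat B_0(p_k)\Omega_0\,dp, \tag{2.6}
$$

where

$$
v_k(p,q)=\frac{P^{(2k)}(0)}{k!\,(4\pi)^{k-1}}\,\frac{\chi(E,q_1)\,\zeta(q_1)}{E+\omega_0(q_1)}\prod_{i=2}^k\frac{\zeta(q_i)}{\omega_0(q_i)},\qquad
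E=\sum_{i=1}^k\omega_0(p_i)-\sum_{i=2}^k\omega_0(q_i).
$$

The functions $v_k$ are smooth and compactly supported, and $v_2(0,0)=g/2\pi$.

Let $V_k$ act on the first $k$ variables with momentum kernel $v_k\,\delta(\sum p_i-\sum q_i)$. On symmetric functions define $h^\varepsilon=K^\varepsilon+W^\varepsilon$ by

$$
(K^\varepsilon u)_\varepsilon=\varepsilon^{-2}\sum_ie(p_i)u_\varepsilon,\qquad
(W^\varepsilon u)_\varepsilon=\varepsilon^{-1}\operatorname{Sym}\sum_{k=2}^3\binom NkV_ku_\varepsilon. \tag{2.7}
$$

This operator need not be symmetric. We will use only its resolvent.

## 3. A uniform error bound

Write $H_\varepsilon=\varepsilon^{-2}(H-Nm)$.

**Theorem 3.1.** *Let $N\ge1$ and $0<\theta<1/2$. The maps $\mathcal I_\varepsilon:L^2_{\rm sym}(\mathbb R^N)\to\mathcal H$ are uniformly bounded, and $\langle\mathcal I_\varepsilon u,\mathcal I_\varepsilon u'\rangle\to\langle u,u'\rangle$ as $\varepsilon\to0$. For $u\in D(h_N^2)$ and all $t\in\mathbb R$,*

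$$
\big\|e^{-itH_\varepsilon}\mathcal I_\varepsilon u-\mathcal I_\varepsilon e^{-ith_N}u\big\|\lesssim\varepsilon^\theta(1+|t|)\big(\|u\|+\|h_N^2u\|\big). \tag{3.1}
$$

*For every $u\in L^2_{\rm sym}$, the left side tends to zero uniformly on bounded time intervals.*

**Remark 3.2.** The case $g<0$ occurs, for example, for $P(\phi)=\phi^6-\phi^4$. Then $h_N$ has an $N$-body bound state with internal energy $-g^2N(N^2-1)/24$ [17]. By (3.1), wave packets of these bound states persist in the field theory for $|t|\ll\varepsilon^{-\theta}$.

Let $\mathfrak A$ be the set of finite sums of operators

$$
\int f(z_1,\dots,z_n)A_1(z_1)\cdots A_n(z_n)\,dz,\qquad A_i\in\{\phi,j\},\quad f\in\mathcal S.
$$

For $A\in\mathfrak A$, put $A(x)=e^{-ix\mathsf p}Ae^{ix\mathsf p}$, and let $A_0$ be the same expression in the free theory. For $k$ points we write $\mathbf r=(x_2-x_1,\dots,x_k-x_1)$.

The first two lemmas turn the Euclidean facts (A)–(C) into estimates in real time.

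**Lemma 3.3.** *For $k\ge1$, $A^1,\dots,A^k\in\mathfrak A$ and every $n$,*

$$
\big\|[\cdots[A^1(x_1),A^2(x_2)],\dots,A^k(x_k)]\,\mathbf 1_\Lambda\big\|\lesssim\langle\mathbf r\rangle^{-n}\prod_i\|A^i\|_{\mathcal S}. \tag{3.2}
$$

*Proof.* Fix a nonnegative $\vartheta\in C_c^\infty(\frac12,1)$ with integral one. For $A\in\{\phi,j\}$ and $0<\tau\le1$, set

$$
M_\tau(A,\xi)=\int\vartheta(\sigma)\,e^{-\sigma\tau H}A(0,\xi)\,e^{-(1-\sigma)\tau H}\,d\sigma .
$$

Let $Y$ be $\Phi$ or $:\!P'(\Phi)\!:$, respectively, smeared with $\tau^{-1}\vartheta(\sigma/\tau)\xi(x)$. By (A), and by the field equation in (B) when $A=j$,

$$
M_\tau\,\mathcal O_\varepsilon Y'=\mathcal O_\varepsilon(Y\,Y'_\tau), \tag{3.3}
$$

where $Y'_\tau$ is $Y'$ shifted by $\tau$ in time.

Take $Y'$ compactly supported and $\xi$ supported in a unit interval. Then $\langle\mathcal O_\varepsilon Y',(M_\tau^*M_\tau)^n\mathcal O_\varepsilon Y'\rangle$ is an expectation containing $2n$ translated or reflected copies of $Y$, with $O(1/\tau)$ copies per square. By (B), it is at most $C_{Y',\tau}(C\tau^{-r}\|\xi\|_{L^2})^{2n}$. The iterated Schwarz inequality with $n\to\infty$, followed by summation over unit intervals, gives

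$$
\|M_\tau(A,\xi)\|\lesssim\tau^{-r}\|\xi\|_{\mathcal S}. \tag{3.4}
$$

Between energies $E$ and $E'$, the operator $M_\tau$ equals $A(0,\xi)$ multiplied by $L(\tau E,\tau E')$, where

$$
L(E,E')=\int\vartheta(\sigma)e^{-\sigma E-(1-\sigma)E'}d\sigma
$$

is smooth and positive. On $[0,1]^2$ we can write $1/L=\iint\rho(t,t')e^{itE+it'E'}dt\,dt'$ with $\rho\in\mathcal S$. Taking $\tau=1/\Lambda$ with $\Lambda\ge1$, we get

$$
\mathbf 1_\Lambda A(0,\xi)\mathbf 1_\Lambda=\iint\rho(t,t')\,e^{it\tau H}\mathbf 1_\Lambda M_\tau\mathbf 1_\Lambda e^{it'\tau H}\,dt\,dt'. \tag{3.5}
$$

Its norm is at most $C\Lambda^r\|\xi\|_{\mathcal S}$, with $C$ independent of $\Lambda$.

Dyadic summation now bounds $(1+H)^{-r}A(0,\xi)(1+H)^{-r}$. Since $[H,A(f)]=iA(\partial_tf)$, it follows for every $l$ that

$$
\|(1+H)^lA(f)(1+H)^{-l-r}\|\lesssim\|f\|_{\mathcal S}.
$$

By the kernel theorem, such bounds hold for all elements of $\mathfrak A$. They are invariant under spatial translation. This proves the case $k=1$.

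For $k\ge2$, cut off the test functions smoothly to balls of radius $c|\mathbf r|$, with $c=c(k)$ small. The nested commutator of the truncated operators vanishes by locality. The discarded parts are $O(\langle\mathbf r\rangle^{-n})$ in each Schwartz seminorm. ∎

**Lemma 3.4.** *Suppose that the test functions of $A\in\mathfrak A$ have Fourier transforms supported in a fixed compact set. Then*

$$
\big|\|A\Omega\|^2-\|A_0\Omega_0\|^2\big|\lesssim\varepsilon\|A\|_{\mathcal S}^2 .
$$

*If $A_0\Omega_0=0$, then*

$$
\|A\Omega\|\lesssim\varepsilon\|A\|_{\mathcal S}. \tag{3.6}
$$

*In particular, $m=1+O(\varepsilon^2)$, $Z=1+O(\varepsilon)$ and $\|J-J^\flat\|_{\mathcal S}\lesssim\varepsilon$.*

*Proof.* *Step 1: Euclidean null vectors.* Let $Y$ be a polynomial supported at positive times with $\mathcal O_0Y=0$. Then $\|\mathcal O_\varepsilon Y\|^2$ vanishes at $\varepsilon=0$.

By (C), its derivative at $0$ is a sum over unit squares, each lying on one side of time zero. Each term is a free scalar product with $\mathcal O_0Y$ as one of its two arguments, so it vanishes. Taylor's formula gives

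$$
\mathcal O_0Y=0\quad\Longrightarrow\quad\|\mathcal O_\varepsilon Y\|\lesssim\varepsilon\|Y\|_{\mathcal S}. \tag{3.7}
$$

*Step 2: a comparison map.* Let $\mathcal V$ consist of the finite-particle Fock vectors $v=(v_n)$ such that $e^{\sum\omega_0(p_i)/4}v_n$ is a Schwartz function. We give $\mathcal V$ the corresponding seminorms.

Fix a nonzero, nonnegative $\vartheta_0\in C_c^\infty(0,\frac18)$. The map $\mathcal O_0$ sends a Wick product of fields smeared in time with $\vartheta_0$ to a Fock vector. The kernel of that vector is the Fourier transform of the spatial test function, multiplied in each variable by

$$
(2\omega_0)^{-1/2}\int\vartheta_0(\sigma)e^{-\sigma\omega_0}d\sigma .
$$

Dividing by these factors, we obtain polynomials $Y_v$, linear and continuous in $v\in\mathcal V$, with $\mathcal O_0Y_v=v$. Set $Tv=\mathcal O_\varepsilon Y_v$. Then $T\Omega_0=\Omega$, and by (C),

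$$
\|Tv\|^2=\|v\|^2+O(\varepsilon\|v\|_{\mathcal S}^2).
$$

Let $M=M_1(A,\xi)$ with $A\in\{\phi,j\}$. Both $H_0$ and the free counterpart $M_0$ preserve $\mathcal V$. For $M_0$ this follows from the factor $e^{-\sigma H_0}$ with $\sigma\ge1/2$.

The vector $HTv$ is represented by a time derivative of $Y_v$, and $MTv$ is represented as in (3.3). Thus $HTv-TH_0v$ and $MTv-TM_0v$ are images under $\mathcal O_\varepsilon$ of polynomials annihilated by $\mathcal O_0$. By (3.7) and Duhamel's formula,

$$
\|e^{itH}Tv-Te^{itH_0}v\|\lesssim\varepsilon\langle t\rangle^r\|v\|_{\mathcal S},\qquad
\|MTv-TM_0v\|\lesssim\varepsilon\|\xi\|_{\mathcal S}\|v\|_{\mathcal S}. \tag{3.8}
$$

*Step 3: products of fields.* Let $\hat f$ have compact support and let $A\in\{\phi,j\}$. On $\mathcal H_\Lambda$, only a compact set of pairs $(E,E')$ contributes to $A(f)$. Dividing by $L$ as in (3.5), we obtain

$$
A(f)\mathbf 1_\Lambda=\iint e^{itH}M_1(A,\xi_{t,t'})\,e^{it'H}\mathbf 1_\Lambda\,dt\,dt' .
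$$

Here $\xi_{t,t'}(x)$ is a Schwartz function of $(t,t',x)$. It depends continuously on $f$ and is the same for all $\varepsilon\ge0$.

By (3.4), (3.8) and induction on the number of factors,

$$
\|A\Omega-TA_0\Omega_0\|\lesssim\varepsilon\|A\|_{\mathcal S}
$$

for products of such fields. The kernel theorem extends this to the operators in the lemma. The first two assertions follow.

Finally, write $B(0)=\phi(f)$. The first assertion and (2.3) show that $Z\to1$. We have

$$
j(f)\Omega=\varepsilon^{-1}(m^2-1)B(0)\Omega .
$$

On the other hand, $j_0(f)\Omega_0=0$, because $P'$ has no term of degree below three. Hence (3.6) gives $m^2-1=O(\varepsilon^2)$. The estimates for $Z$ and $J$ now follow from (2.3) and (2.1). ∎

We call a family $D(x_1,\dots,x_k)\in\mathfrak A$ a *cluster* if it is covariant under common translations and has the following properties, uniformly in $\varepsilon$:

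- it raises the energy by at least $1/2$;
- its test functions have Fourier transforms supported in a fixed compact set;
- each Schwartz seminorm of $D(0,\mathbf r)$ grows at most polynomially in $\mathbf r$;
- $\|D(0,\mathbf r)\Omega\|\lesssim\langle\mathbf r\rangle^{-n}$ for every $n$.

A cluster is *null* if $D_0\Omega_0=0$. By Lemma 3.3, $D_k$ and $D_k^\flat$ are clusters. Fix $0<\eta<1$.

**Lemma 3.5.** *For $\psi\in L^2(\mathbb R;\mathcal H_\Lambda)$,*

$$
\Big\|\int B(x)\psi(x)\,dx\Big\|\lesssim\|\psi\|_{L^2}. \tag{3.9}
$$

*For a cluster $D$, any $F\in L^2(\mathbb R^N)$ and every $n$,*

$$
\Big\|\int F(x)B(x_{k+1})\cdots B(x_N)D(x_1,\dots,x_k)\Omega\,dx\Big\|\lesssim\|\langle\mathbf r\rangle^{-n}F\|_{L^2}. \tag{3.10}
$$

*If $D$ is null, the right side may be multiplied by $\varepsilon^{1-\eta}$.*

*Proof.* The first part is the argument of [4]. Restrict $x$ to a bounded interval. Let $q(\Lambda)$ be the best constant in

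$$
\int\|B(x)^*\psi'\|^2dx\le q(\Lambda)\|\psi'\|^2,\qquad \psi'\in\mathcal H_\Lambda .
$$

Then $q(\Lambda)=0$ for $\Lambda<0.9$. Expanding the square and using (3.2),

$$
\begin{aligned}
\Big\|\int B\psi\,dx\Big\|^2&=\iint\big\langle\psi(x),[B(x)^*,B(x')]\psi(x')\big\rangle+\iint\big\langle B(x')^*\psi(x),B(x)^*\psi(x')\big\rangle\\
&\le\big(C_\Lambda+q(\Lambda)\big)\|\psi\|_{L^2}^2 .
\end{aligned}
$$

By duality, $q(\Lambda+0.9)\le C_\Lambda+q(\Lambda)$. Induction proves (3.9), with a constant independent of the interval.

For the second part, put $X=D(0,\mathbf r)\Omega$. Since $D^*\Omega=0$, the scalar product $\langle X,e^{-ix\mathsf p}X\rangle$ is the vacuum expectation of a commutator. By (3.2), it is bounded by $C_n\langle\mathbf r\rangle^{r(n)}\langle x\rangle^{-n}$.

It is also bounded by $\|X\|^2\le C_n\langle\mathbf r\rangle^{-n}$. For a null cluster, (3.6) gives the further bound $C\varepsilon^2\langle\mathbf r\rangle^r$. Geometric means of these bounds yield

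$$
\int|\langle X,e^{-ix\mathsf p}X\rangle|\,dx\lesssim\langle\mathbf r\rangle^{-2n},
$$

with the additional factor $\varepsilon^{2-2\eta}$ in the null case.

By Young's inequality, $\|\int\xi(x)e^{-ix\mathsf p}X\,dx\|\lesssim\langle\mathbf r\rangle^{-n}\|\xi\|_{L^2}$, with the factor $\varepsilon^{1-\eta}$ in the null case. Now apply (3.9) to the remaining $N-k$ variables, and the Schwarz inequality in $\mathbf r$. ∎

The next lemma shows that the vectors $\Psi(F)$ have approximately the structure of a Fock space.

**Lemma 3.6.** *For every $F\in L^2(\mathbb R^N)$,*

$$
\|\Psi(F)-\Psi(\operatorname{Sym}F)\|\lesssim\varepsilon^{1-\eta}\|F\|. \tag{3.11}
$$

*For symmetric $F$ and $F'$,*

$$
\Big(\int\big\|B(x)^*\Psi(F)-\sqrt N\,\Psi\big((\Gamma(p_1)F)(x,\cdot)\big)\big\|^2dx\Big)^{1/2}\lesssim\varepsilon^{1-\eta}\|F\|, \tag{3.12}
$$

$$
\Big|\langle\Psi(F'),\Psi(F)\rangle-\Big\langle F',\prod_i\Gamma(p_i)F\Big\rangle\Big|\lesssim\varepsilon^{1-\eta}\|F'\|\,\|F\|. \tag{3.13}
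$$

*Proof.* Exchanging two neighbouring factors produces a commutator $[B,B]$. Move it to the vacuum by (2.4). All resulting clusters are null, since free creation operators commute. Lemma 3.5 gives (3.11).

For (3.12), apply (2.4) with $X=B(x)^*$. The term $S=\emptyset$ vanishes. The vector $B(x)^*B(x')\Omega$ has energy at most $0.2$, so it is a multiple of $\Omega$. By (2.3), the terms with $|S|=1$ therefore give exactly the main term.

If $|S|\ge2$, the commutator $[B(x)^*,B_S]$ vanishes in the free theory. By (3.2) and (3.6), its action on $\Omega$ has norm $O(\varepsilon^{1-\eta}\langle\mathbf r\rangle^{-n})$, where $\mathbf r=(x_i-x)_{i\in S}$. Using (3.9) and then the Schwarz inequality in the variables $x_i$, $i\in S$, we obtain (3.12).

Finally,

$$
\Psi(F')=N^{-1/2}\int B(x)\Psi(F'(x,\cdot))\,dx,
$$

so (3.13) follows from (3.12) by induction on $N$. ∎

We can now estimate the error made by replacing the field Hamiltonian with $h^\varepsilon$.

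**Lemma 3.7.** *For symmetric $u\in H^{1+\theta}(\mathbb R^N)$,*

$$
\|H_\varepsilon\mathcal I_\varepsilon u-\mathcal I_\varepsilon h^\varepsilon u\|\lesssim\varepsilon^\theta\|u\|_{H^{1+\theta}}. \tag{3.14}
$$

*Proof.* By density we may assume that $u$ is a Schwartz function. Normalize $\|u\|_{H^{1+\theta}}=1$, and put $F=u_\varepsilon$ and $\eta=\frac12-\theta$. The part of $F$ with momentum outside any fixed neighbourhood of zero has norm $O(\varepsilon^{1+\theta})$.

For the remaining part, fix the relative positions $\mathbf r$ of the first $k$ variables. The Schwarz inequality in the relative momenta bounds the squared $L^2$ norm of this restriction by

$$
C\int_{\mathbb R^{k-1}\cap\{|p|\le C\}}\langle p/\varepsilon\rangle^{-2-2\theta}\,dp .
$$

Consequently,

$$
\|\langle\mathbf r\rangle^{-k}F\|\lesssim
\begin{cases}\varepsilon^{1/2},&k=2,\\ \varepsilon,&k=3,\\ \varepsilon^{1+\theta},&k\ge4.\end{cases} \tag{3.15}
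$$

Divide (2.5) by $\varepsilon^2$. Its first term becomes $\mathcal I_\varepsilon K^\varepsilon u$, and the other terms carry the factor $\varepsilon^{-1}$. Those with $k\ge4$ are $O(\varepsilon^\theta)$ by (3.10) and (3.15). For $k=2,3$ we make four replacements.

1. Replace $J$ by $J^\flat$. By Lemma 3.4, the difference is $\varepsilon$ times a cluster. The error is $O(\varepsilon^{1/2})$.

2. Insert the cutoffs $\zeta(p_1)\cdots\zeta(p_k)$, which produces $D_k^\flat$. The discarded part of $F$ has norm $O(\varepsilon^{1+\theta})$. The error is $O(\varepsilon^\theta)$.

3. Replace $D_k^\flat(x)$ by $\int V_k(x',x)B(x_1')\cdots B(x_k')\,dx'$. The kernel $V_k(x',x)$ decreases rapidly in all differences of its arguments, so this operator is a cluster. By (2.6), the difference is a null cluster. The error is $O(\varepsilon^{-1}\varepsilon^{1-\eta}\varepsilon^{1/2})=O(\varepsilon^\theta)$.

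4. Symmetrize the resulting wave function. The decay of the kernel gives $\|V_kF\|\lesssim\|\langle\mathbf r\rangle^{-k}F\|\lesssim\varepsilon^{1/2}$. By (3.11), the error is again $O(\varepsilon^\theta)$.

What remains is $\mathcal I_\varepsilon W^\varepsilon u$. ∎

**Lemma 3.8.** *There is $z=i\beta$, with $\beta>0$ independent of $\varepsilon$, such that for $G\in L^2_{\rm sym}$,*

$$
\|(h^\varepsilon-z)^{-1}G\|_{H^{1+\theta}}\lesssim\|G\|,\qquad
\|(h^\varepsilon-z)^{-1}G-(h_N-z)^{-1}G\|\lesssim\varepsilon^\theta\|G\|. \tag{3.16}
$$

*Proof.* Consider an operator acting on $k$ variables with momentum kernel $w(\kappa,\lambda)\delta(\sum\kappa_i-\sum\lambda_i)$. For $a,b\ge0$, its squared norm from $H^a$ to $H^{-b}$ is at most a constant times

$$
\sup_Q\iint_{\sum\kappa_i=\sum\lambda_i=Q}|w(\kappa,\lambda)|^2\langle\kappa\rangle^{-2b}\langle\lambda\rangle^{-2a}\,d\kappa\,d\lambda. \tag{3.17}
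$$

This is the Hilbert–Schmidt bound at fixed total and spectator momenta.

The kernels in $W^\varepsilon$ are $v_2(\varepsilon\kappa,\varepsilon\lambda)$ and $\varepsilon v_3(\varepsilon\kappa,\varepsilon\lambda)$. The interaction in $h_N$ has the kernel $g/2\pi$. Take $a=1$ and $b=1-\theta>\frac12$ in (3.17). The two-body operators are uniformly bounded from $H^1$ to $H^{\theta-1}$. The three-body operator has norm

$$
O(\varepsilon^{1-\theta}|\log\varepsilon|^{1/2})=O(\varepsilon^\theta).
$$

The symbol of $K^\varepsilon$ is comparable to $|\kappa|^2$. Hence $(K^\varepsilon-i\beta)^{-1}$ has norm $O(\beta^{-\theta/2})$ from $H^{\theta-1}$ to $H^1$. For large fixed $\beta$, a Neumann series therefore inverts $h^\varepsilon-z:H^1\to H^{-1}$, uniformly in $\varepsilon$.

For $u=(h^\varepsilon-z)^{-1}G$, the equation

$$
u=(K^\varepsilon-z)^{-1}(G-W^\varepsilon u)
$$

gives the first estimate. The same argument applies to $h_N$.

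Next, since $m=1+O(\varepsilon^2)$ and $v_2(0,0)=g/2\pi$,

$$
\big|K^\varepsilon(\kappa)-\tfrac12|\kappa|^2\big|\lesssim\varepsilon^\theta\langle\kappa\rangle^{2+\theta},\qquad
\Big|v_2(\varepsilon\kappa,\varepsilon\lambda)-\frac g{2\pi}\Big|\lesssim\varepsilon^\theta\big(\langle\kappa\rangle^\theta+\langle\lambda\rangle^\theta\big).
$$

With $a=1+\theta$ and $b=1$ in (3.17), these bounds imply

$$
\|h^\varepsilon-h_N\|_{H^{1+\theta}\to H^{-1}}\lesssim\varepsilon^\theta .
$$

The resolvent identity gives the second estimate. ∎

*Proof of Theorem 3.1.* Uniform boundedness follows from (3.9). Convergence of scalar products follows from (3.13), since $\Gamma(\varepsilon\kappa)\to1$ pointwise and boundedly.

Put $R_\varepsilon=(H_\varepsilon-z)^{-1}$ and $R=(h_N-z)^{-1}$. Since $H_\varepsilon$ is self-adjoint, $\|R_\varepsilon\|\le1/\beta$. Apply (3.14) to $u=(h^\varepsilon-z)^{-1}G$ and use (3.16). This gives

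$$
\|R_\varepsilon\mathcal I_\varepsilon-\mathcal I_\varepsilon R\|\lesssim\varepsilon^\theta. \tag{3.18}
$$

Moreover,

$$
\frac d{dt}\Big(e^{itH_\varepsilon}R_\varepsilon\mathcal I_\varepsilon R\,e^{-ith_N}\Big)=ie^{itH_\varepsilon}\big(\mathcal I_\varepsilon R-R_\varepsilon\mathcal I_\varepsilon\big)e^{-ith_N}.
$$

Integrate in time, and use (3.18) once more at each endpoint to replace $R_\varepsilon\mathcal I_\varepsilon R$ by $\mathcal I_\varepsilon R^2$. This proves (3.1). The last assertion follows by density. ∎

## 4. Convergence of the fields and of the scattering matrix

The results of this section describe the limit through the field itself and through its scattering states.

### 4.1. Wightman functions

Let $h=\bigoplus_Nh_N$ on the bosonic Fock space over $L^2(\mathbb R)$, with vacuum $\Omega_F$. For $f\in\mathcal S(\mathbb R^2)$, define

$$
\psi_\varepsilon^*(f)=\sqrt2\iint e^{-imt/\varepsilon^2}f(t,y)\varphi(t,y)\,dt\,dy,\qquad
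\psi^*(f)=\int e^{ith}a^*(f(t,\cdot))\,e^{-ith}\,dt .
$$

Let $\psi_\varepsilon(f)$ and $\psi(f)$ be their adjoints. The following theorem is the precise form of (1.3).

**Theorem 4.1.** *For all $f_1,\dots,f_n\in\mathcal S(\mathbb R^2)$, and any choice of $\psi^\#=\psi$ or $\psi^*$ in each factor,*

$$
\lim_{\varepsilon\to0}\big\langle\Omega,\psi_\varepsilon^\#(f_1)\cdots\psi_\varepsilon^\#(f_n)\Omega\big\rangle=\big\langle\Omega_F,\psi^\#(f_1)\cdots\psi^\#(f_n)\Omega_F\big\rangle .
$$

*Proof.* In the variables of (1.2), the Fourier transform of the test function of $\psi^*_\varepsilon(f)$ is concentrated at $(m,0)$, on the scales $\varepsilon^2$ and $\varepsilon$. Its product with $1-\chi$ is $O(\varepsilon^l)$ in every Schwartz seminorm, for every $l$. Each seminorm of the full test function grows at most like a power of $1/\varepsilon$.

By Lemma 3.3, we may therefore replace $\psi_\varepsilon^*(f)$ by

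$$
\int e^{-imt/\varepsilon^2}e^{itH/\varepsilon^2}B_t\,e^{-itH/\varepsilon^2}dt,\qquad B_t=\int\varepsilon^{1/2}f(t,\varepsilon x)B(x)\,dx. \tag{4.1}
$$

By (3.9), these operators and their adjoints are uniformly bounded on each $\mathcal H_\Lambda$. They change the energy by at most $1.1$.

For every finite-particle vector $u$, (3.11) and (3.12) give

$$
\|B_t\mathcal I_\varepsilon u-\mathcal I_\varepsilon a^*(f(t,\cdot))u\|\to0,\qquad
\|B_t^*\mathcal I_\varepsilon u-\mathcal I_\varepsilon a(f(t,\cdot))u\|\to0 .
$$

Apply Theorem 3.1 to the two propagators in (4.1). Their rest phases cancel the factor $e^{-imt/\varepsilon^2}$. By dominated convergence in $t$, the operator (4.1) maps $\mathcal I_\varepsilon u$ to $\mathcal I_\varepsilon\psi^*(f)u+o(1)$. The same holds for the adjoints.

Now use induction on $n$. The conclusion follows because $\mathcal I_\varepsilon\Omega_F=\Omega$, and $\Omega$ is orthogonal to the range of $\mathcal I_\varepsilon$ for each $N\ge1$. ∎

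### 4.2. Scattering

Let $N\ge2$. Let $u$ be symmetric, with $\hat u\in C_c^\infty$ supported where the momenta $\kappa_1,\dots,\kappa_N$ are distinct. The incoming and outgoing Haag–Ruelle states are

$$
\Psi_\varepsilon^{\rm in/out}(u)=\lim_{t\to\mp\infty}e^{itH_\varepsilon}\mathcal I_\varepsilon e^{-itK^\varepsilon}u .
$$

Their normalized momentum wave function is $\prod_i\Gamma(p_i)^{1/2}\widehat{u_\varepsilon}$, and $\Gamma=1+O(\varepsilon)$ on its support. Define the Bethe scattering matrix by

$$
\widehat{Su}(\kappa)=\prod_{i<l}s(|\kappa_i-\kappa_l|)\,\hat u(\kappa),\qquad s(\nu)=\frac{\nu-ig}{\nu+ig}.
$$

**Theorem 4.2.** *For every such $u$ and every $\theta<1/2$,*

$$
\big\|\Psi_\varepsilon^{\rm in}(u)-\Psi_\varepsilon^{\rm out}(Su)\big\|\le C_{u,\theta}\,\varepsilon^\theta .
$$

In particular, the total probability of a change in particle number is $O(\varepsilon^{2\theta})$. No assumption of asymptotic completeness is needed.

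*Proof.* Constants in this proof may depend on $u$. Let $w$ be the symmetric function given on $y_1<\dots<y_N$ by

$$
w(y)=(2\pi)^{-N/2}\int e^{i\kappa\cdot y}\,\hat u(\kappa)\prod_{\substack{i<l\\ \kappa_i<\kappa_l}}s(\kappa_l-\kappa_i)\,d\kappa .
$$

This superposition of Bethe waves [15] satisfies $(\partial_{i+1}-\partial_i)w=gw$ on $y_i=y_{i+1}$. It belongs to the domain of every power of $h_N$, and it evolves by inserting $e^{-it|\kappa|^2/2}$ in the integral.

By nonstationary phase, only decreasing momenta contribute in this sector as $t\to-\infty$, and only increasing momenta as $t\to+\infty$. Hence, for every $n$,

$$
\|e^{-ith_N}w-e^{it\Delta/2}u\|\lesssim|t|^{-n}\quad(t\le-1),\qquad
\|e^{-ith_N}w-e^{it\Delta/2}Su\|\lesssim t^{-n}\quad(t\ge1). \tag{4.2}
$$

Put $u_t=e^{-itK^\varepsilon}u$ and $X(t)=e^{itH_\varepsilon}\mathcal I_\varepsilon u_t$. We estimate $X(t)$ for $t\le-1$ in two ways.

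First, $\|u_t-e^{it\Delta/2}u\|\lesssim\varepsilon^2|t|$. Together with (4.2) and Theorem 3.1, this gives

$$
\|X(t)-\mathcal I_\varepsilon w\|\lesssim\varepsilon^\theta|t|+|t|^{-n}. \tag{4.3}
$$

Second, (2.5) and (3.10), with $|x_1-x_2|\ge|y_1-y_2|$, give

$$
\|X'(t)\|\lesssim\varepsilon^{-1}\|\langle y_1-y_2\rangle^{-n-1}u_t\|\lesssim\varepsilon^{-1}|t|^{-n-1}.
$$

The last step is again nonstationary phase. It is uniform in $\varepsilon$, because $K^\varepsilon(\kappa)\to|\kappa|^2/2$ with all derivatives on $\operatorname{supp}\hat u$. Thus the limit defining the incoming state exists, and

$$
\|X(t)-\Psi_\varepsilon^{\rm in}(u)\|\lesssim\varepsilon^{-1}|t|^{-n}. \tag{4.4}
$$

Take $|t|=\varepsilon^{-a}$ in (4.3) and (4.4), with $a>0$ small and $n$ large. Then

$$
\|\Psi_\varepsilon^{\rm in}(u)-\mathcal I_\varepsilon w\|\lesssim\varepsilon^{\theta-a}.
$$

The same argument at positive times, with $Su$ in place of $u$, gives

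$$
\|\Psi_\varepsilon^{\rm out}(Su)-\mathcal I_\varepsilon w\|\lesssim\varepsilon^{\theta-a}.
$$

Since $\theta<1/2$ and $a>0$ are arbitrary, the theorem follows. ∎

## 5. Conclusion

The P(φ)₂ quantum field theory converges to the Lieb–Liniger Bose gas as the speed of light tends to infinity. The convergence holds for the dynamics of any fixed number of particles, for all Wightman functions, and for the scattering matrix.

The multiscale decomposition treats the vacuum and the one-particle states exactly. It reduces the interaction to localized terms, which need only be compared with the free field to first order. A second estimate, valid at long times, carries the result to infinite time for scattering states.

The constants depend on the particle number, so the limit at positive density is not covered. We also do not claim that the exponent $1/2$ is optimal.
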